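\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{convention}[theorem]{Convention}
\numberwithin{equation}{section}

\newcommand{\Q}{\mathbb Q}
\newcommand{\F}{\mathbb F}
\newcommand{\Fpbar}{\overline{\mathbb F}_p}
\newcommand{\E}{\mathbb E}
\newcommand{\bA}{\mathbf A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cS}{\mathcal S}
\newcommand{\cX}{\mathcal X}
\newcommand{\Kb}{\overline K}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title[Goncharov's freeness conjecture for surfaces]{Goncharov's freeness conjecture for surfaces over $\Fpbar$}
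\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the motivic Lie coalgebra of $\Fpbar(x,y)$ is cofree modulo its part of weight one, as conjectured by Goncharov.
The same holds for the function field of any surface over $\Fpbar$ dominated by a product of curves, and more generally of any surface satisfying Parshin's conjecture.
We deduce this from an unconditional theorem about all surfaces over $\Fpbar$: modulo unramified classes, every symbol of degree two with a polynomial in logarithms as coefficient has a primitive of the same kind.
We first classify the real-valued additive relations carried by the intersection points of moving curves over a large finite field.
We then apply the classification to residues of symbols.
\end{abstract}

\maketitle

\section*{Introduction}

Mixed Tate motives over a field $F$ are expected to be the graded comodules over a Lie coalgebra $\cL(F)=\bigoplus_{n\geq1}\cL_n(F)$ with $\cL_1(F)=F^\times\otimes\Q$.
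Bloch and K\v r\'\i\v z \cite{BK} constructed such a Lie coalgebra from algebraic cycles, and we use their definition.
It is not cofree when $K_2(F)\otimes\Q\neq0$.
Goncharov conjectured that it becomes cofree once the logarithms are divided out, that is,
\begin{equation}\label{eq: freeness}
\cL(F)/\cL_1(F)\ \text{ is a cofree Lie coalgebra.}
\end{equation}
See \cite{Go1,Go2} and \cite[Conjecture 3.8(i)]{Du}.
This is the reason why his polylogarithmic complexes, which are much smaller than the standard complex of $\cL(F)$, are expected to compute motivic cohomology.
Our aim is to prove \eqref{eq: freeness} for fields of transcendence degree two over $\Fpbar$, subject to a hypothesis on $K$-groups which is known for many surfaces.

Let us recall what is known.
For a number field or a global function field, $\cL(F)$ is itself cofree by the computations of $K$-groups due to Borel and Harder, and \eqref{eq: freeness} follows formally.
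For the Lie coalgebra of formal multiple polylogarithms over a quadratically closed field, Charlton, Gangl, Radchenko and Rudenko \cite[Corollary 6]{CGRR} deduced cofreeness from the depth one case of Goncharov's depth conjecture.
Kupers, Rudenko and Sierra \cite{KRS} recently proposed another model of $\cL(F)$ and studied it in low weights.
We know of no earlier proof of \eqref{eq: freeness} for the function field of a surface.

In positive characteristic the problem has an elementary form.
There the rational motivic cohomology of $F$ should reduce to Milnor $K$-theory.
Granting this, the $K(\pi,1)$-conjecture of \cite{BK} says that $K^M_*(F)\otimes\Q$ is a Koszul algebra \cite{BGS}, \cite[\S1.2]{Po2}.
Positselski \cite{Po1} formulated the stronger expectation corresponding to \eqref{eq: freeness}: the kernel of $\bigwedge^*(F^\times\otimes\Q)\to K^M_*(F)\otimes\Q$ should be a Koszul module over the exterior algebra.

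Let $Y$ be a smooth projective connected surface over $k=\Fpbar$, let $F=k(Y)$, and put $V=F^\times\otimes\Q$.
Let $\Kb_2$ be the quotient of $K_2(F)\otimes\Q$ by the classes whose tame symbols along all curves on $Y$ vanish.
Then
\[\Kb=\Q\oplus V\oplus\Kb_2\]
is a graded quotient algebra of $K_*^M(F)\otimes\Q$.
It depends only on $F$, and conjecturally it is all of $K_*^M(F)\otimes\Q$.
Our main result is the following.

\begin{theorem}[Theorem \ref{thm: main}]\label{thm: A}
For every $m\geq0$, the map
\[\kappa_m\colon\Sym^{m+1}V\otimes V\to\Sym^mV\otimes\Kb_2,\qquad
f_0\cdots f_m\otimes u\mapsto\sum_{i=0}^mf_0\cdots\widehat{f_i}\cdots f_m\otimes\{f_i,u\}\]
is surjective.
\end{theorem}

One may read $\kappa_m$ as the exterior derivative of $\log f_0\cdots\log f_m\,d\log u$, so that the theorem is a Poincar\'e lemma.
By adjoining logarithms to a minimal model, we obtain the following consequences.

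\begin{theorem}[Results in \S\ref{sec: freeness}]\label{thm: B}
\leavevmode
\begin{enumerate}
\item (Koszulity). For every $Y$, the algebra $\Kb$ is Koszul, and the kernel of $\bigwedge^*V\to\Kb$ is a Koszul module over $\bigwedge^*V$ generated in degree two.
\item (Freeness). Suppose that $K_i(Y)\otimes\Q=0$ for $i>0$.
Then $K_*^M(F)\otimes\Q=\Kb$, the $K(\pi,1)$-conjecture holds for $F$, and $\cL(F)/\cL_1(F)$ is cofree.
\item (Examples). The conclusions of (2) hold if $Y$ is dominated by a product of curves, for instance if $Y$ is a rational, abelian or Kummer surface.
\end{enumerate}
\end{theorem}

The hypothesis in (2) is Parshin's conjecture for $Y$.
We do not prove it, so for a general surface our unconditional results are Theorem \ref{thm: A} and Theorem \ref{thm: B}(1).
Goncharov also predicted that classical polylogarithms cogenerate $\cL(F)/\cL_1(F)$, and we do not address this.

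The proof of Theorem \ref{thm: A} starts from a count.
Let curves $A$ and $B$ move in families of dimensions $a$ and $b$ over $\F_q$.
A positive proportion of the $q^{a+b}$ pairs meet only in rational points, while the residues of the corresponding symbols involve only about $q^{a+1}+q^{b+1}$ pointed curves.
A linear form on the cokernel of $\kappa_m$ therefore solves a heavily overdetermined system.
We determine the relevant part of its solutions by a second moment estimate.
This is in the spirit of Garland's method \cite{Ga}.
It combines Hoeffding's orthogonal decomposition \cite{Ho} with the use of Lang--Weil estimates and the Cauchy--Schwarz inequality familiar from Tao's regularity lemma \cite{Tao}.
Two more ideas are borrowed.
We prescribe the intersection of a moving curve with a fixed divisor using the torsion of Picard groups over $k$, as in Artin \cite{Ar}.
We finish by varying an integer slope, a Vandermonde argument like the one in \cite[\S2]{CGRR}.

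\tableofcontents

Part \ref{part: curves} contains no $K$-theory.
In \S\ref{sec: pinned} we count curves with prescribed behaviour along a divisor.
In \S\ref{sec: configurations} we turn the counts into estimates for conditional expectations, and in \S\ref{sec: rigidity} we classify additive relations.
Part \ref{part: symbols} treats symbols.
After fixing notation for residues in \S\ref{sec: residues}, we prove Theorem \ref{thm: A} in \S\ref{sec: poincare} and Theorem \ref{thm: B} in \S\ref{sec: freeness}.

\part{Curves over finite fields: additive relations among intersection points}\label{part: curves}

We study a curve $B$ together with finitely many curves $A_\alpha$ which meet it in rational points.
The goal is Theorem \ref{thm: rigidity}.

\section{Pinned families of curves}\label{sec: pinned}

This section introduces the families of curves that we use and proves the only counting result that we need.

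\begin{convention}
Throughout, $Y$ is a smooth projective connected surface over $k=\Fpbar$, and a \emph{curve} is an integral closed curve on $Y$.
In Part \ref{part: curves} we fix a reduced divisor $D\subset Y$ containing an ample curve, and put $U=Y\setminus D$.
Thus every curve meets $D$.
\end{convention}

\begin{definition}
\leavevmode
\begin{enumerate}
\item A \emph{pinned family} is an affine space of sections of a line bundle $L$ of the form
\[\cS=\sigma_0+H^0(Y,L(-\tau D))\subset H^0(Y,L),\qquad\tau\geq1,\]
where $\sigma_0$ vanishes identically on no component of $D$, and $H^0(Y,L(-\tau D))\to H^0(T,L|_T)$ is surjective for every subscheme $T\subset U$ of length at most $8$.
\item A \emph{member} of $\cS$ is a divisor $\dv\sigma$, with $\sigma\in\cS$, which is integral and is smooth at its points in $U$.
\item Pinned families $\cS$ and $\cS'$ are \emph{compatible} if, at each point of $D$, the local intersection number of $\dv\sigma$ and $\dv\sigma'$ is finite and independent of $\sigma\in\cS$ and $\sigma'\in\cS'$.
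\end{enumerate}
\end{definition}

A member determines its section, and all members meet $D$ in the same subscheme.
If $\cS$ and $\cS'$ are compatible, then $\dv\sigma$ and $\dv\sigma'$ never have a common component, since it would meet $D$.
The number of their intersection points in $U$, counted with multiplicity, is therefore a constant $n(\cS,\cS')\geq8$.

We always take $\F_q$ to contain a fixed field of definition of $Y$, $D$ and the finitely many families under discussion.
We write $X\approx X'$ for $X=(1+O(q^{-1/2}))X'$.

\begin{lemma}\label{lem: count}
Let $\cS$ be a pinned family, and let $C_1,\dots,C_r$, with $r\geq0$, be distinct members of families compatible with $\cS$, defined over $\F_q$.
Let $\Pi\subset U(\F_q)$ have at most three elements, and let $\Pi'\subset U\setminus\Pi$ be a finite set defined over $\F_q$.
Consider the members $C$ of $\cS$ over $\F_q$ which contain $\Pi$, avoid $\Pi'$, and meet each $C_j\cap U$ transversally and only in $\F_q$-points.
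Equip $C$ with an ordering of each set $(C\cap C_j\cap U)\setminus\Pi$.
The number of these objects is $\approx q^{\dim\cS-|\Pi|}$, with an implied constant depending only on the families, $r$ and $|\Pi'|$.
\end{lemma}

\begin{proof}
The sections vanishing on $\Pi$ form an affine space $\cS_\Pi$ of dimension $\dim\cS-|\Pi|$.
Subschemes of $U$ of length at most $8$ impose independent conditions.
Hence the usual dimension counts show that the divisor of a general $\sigma\in\cS_\Pi$ avoids $\Pi'$, is smooth in $U$, and is transversal to each $C_j$ in $U$, including at $\Pi$.
It is irreducible by Bertini's theorem \cite[Th\'eor\`eme 6.3]{Jo}, since the system has no fixed component and embeds an open subset of $Y$.

Let $m_j$ be the number of points of $(\dv\sigma\cap C_j\cap U)\setminus\Pi$.
Over a dense open subset of $\cS_\Pi$, the orderings form a torsor under $\prod_j\mathfrak S_{m_j}$.
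All the sets involved vary in constructible families.
By the Lang--Weil estimate \cite{LW}, it is enough to show that the geometric monodromy group of this torsor is the full product.
We follow the standard argument of \cite{Hr}.

The variety
\[J_j=\{(\sigma,P)\in\cS_\Pi\times((C_j\cap U)\setminus\Pi)\mid\sigma(P)=0\}\]
is an affine space bundle over a smooth irreducible curve.
The analogous variety for two distinct points is an affine space bundle over an irreducible surface.
So the monodromy is doubly transitive on the $j$-th set.
It remains to find a monodromy element which is a transposition on the $j$-th set and the identity on the others.

Fix $P_0\in C_j\cap U$ outside $\Pi$ and the other curves.
Let $\sigma_1$ be general among the sections in $\cS_\Pi$ vanishing to order at least two along $C_j$ at $P_0$.
Dimension counts with subschemes of length at most $7$ show that this order is exactly two, and that all other zeros of $\sigma_1$ on the curves $C_l\cap U$ are simple.
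Let $R$ be the strict henselization of $\cS_\Pi$ at $\sigma_1$.
The map $J_l\to\cS_\Pi$ is quasi-finite between smooth varieties of equal dimension, hence flat, and its fibre at $\sigma_1$ has the generic length $m_l$.
So its base change to $R$ is finite.
This base change is a disjoint union of copies of $\operatorname{Spec}R$, except that for $l=j$ there is one local component of degree two.
That component is regular, hence integral.
The absolute Galois group of the fraction field of $R$ therefore supplies the required transposition.
\end{proof}

\section{Configurations and conditional expectations}\label{sec: configurations}

Here we show that certain conditional expectations on a space of configurations almost commute.

Fix a pinned family $\cB$ and finitely many pinned families $\cS_\alpha$, $\alpha\in I$, each compatible with $\cB$.
The $\cS_\alpha$ need not be distinct.
Fix a partition $I=I_0\sqcup\dots\sqcup I_m$ into nonempty \emph{blocks}.
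Put $n_\alpha=n(\cS_\alpha,\cB)$ and
\[\Lambda_i=\{(\alpha,\nu)\mid\alpha\in I_i,\ 1\leq\nu\leq n_\alpha\},\qquad\Lambda=\Lambda_0\sqcup\dots\sqcup\Lambda_m.\]

\begin{definition}
A \emph{configuration} consists of members $B$ of $\cB$ and $A_\alpha$ of $\cS_\alpha$ over $\F_q$, together with pairwise distinct points $P_\lambda\in U(\F_q)$, $\lambda\in\Lambda$, such that $P_{(\alpha,\nu)}\in A_\alpha\cap B$.
We denote by $W$ the set of configurations, with its uniform probability measure.
\end{definition}

In a configuration, $A_\alpha$ meets $B\cap U$ transversally and exactly in the points $P_{(\alpha,\nu)}$.
In particular these points lie on no other $A_\beta$.

Let $\cX$ be the set of the variables $B$, $A_\alpha$, $P_\lambda$.
We use the subsets
\begin{gather*}
\bA=\{A_\alpha\mid\alpha\in I\},\qquad\bA^i=\{A_\alpha\mid\alpha\notin I_i\},\\
N^i=\{B\}\cup\bA^i\cup\{P_\lambda\mid\lambda\notin\Lambda_i\},\qquad N^{ij}=N^i\cap N^j,
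\end{gather*}
and write $S+\lambda$ for $S\cup\{P_\lambda\}$.
A \emph{value} of $S\subset\cX$ assigns members over $\F_q$ and points of $U(\F_q)$ to the variables in $S$, subject to those of the following conditions which involve only variables in $S$: the $A_\alpha$ are distinct, the $P_\lambda$ are distinct and lie on $B$, and $P_{(\alpha,\nu)}\in A_\beta$ exactly when $\beta=\alpha$.

Let $\chi(S)$ be the expected dimension of the set of values.
It is the sum of the dimensions of the families of the curves in $S$, plus twice the number of points in $S$, minus the number of prescribed incidences within $S$.
Put $d(S)=\chi(\cX)-\chi(S)$.
We call $S$ \emph{standard} if it is of one of the following kinds:
\begin{itemize}
\item[(I)] $S$ consists of $B$, all curves and points of some blocks, and at most two points from each of the other blocks;
\item[(II)] $S$ consists of some of the $A_\alpha$ and at most two points.
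\end{itemize}

\begin{lemma}\label{lem: extension}
Every value of a standard set $S$ extends to $\approx q^{d(S)}$ configurations.
In particular, the image of the uniform measure on $W$ has density $\approx1$ with respect to the uniform probability measure on the values of $S$.
\end{lemma}

\begin{proof}
In case (I), add the missing curves $A_\alpha$ with their points one at a time.
Apply Lemma \ref{lem: count} with $C_1=B$, with $\Pi$ the given points that must lie on $A_\alpha$, and with $\Pi'$ all other points already present.
In case (II), first add the missing $A_\alpha$ by Lemma \ref{lem: count} with $r=0$, discarding the boundedly many choices equal to a curve already present.
Then add $B$ and the remaining points, taking for $\Pi$ the given points and for $\Pi'$ the points of $U$ lying on two of the $A_\alpha$.
In both cases the exponents add up to $d(S)$.
\end{proof}

Let $H_S\subset L^2(W)$ be the space of real functions depending only on the variables in $S$, and let $\E_S$ be the orthogonal projection onto it.
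Put $\varepsilon=q^{-1/4}$.

\begin{proposition}\label{prop: mixing}
We have $\|\E_S\E_{S'}-\E_{S\cap S'}\|=O(\varepsilon)$ for the following pairs $(S,S')$:
\begin{itemize}
\item[(a)] $(\bA+\lambda,\ \bA+\mu)$ with $\lambda\neq\mu$;
\item[(b)] $(N^i+\lambda,\ N^i+\mu)$ with $\lambda\neq\mu$ in $\Lambda_i$;
\item[(c)] $(N^i+\lambda,\ N^j+\mu)$ with $\lambda\in\Lambda_i$, $\mu\in\Lambda_j$ and $i\neq j$;
\item[(d)] $(\bA+\lambda+\mu,\ N^i+\lambda)$ with $\lambda\in\Lambda_i$ and any $\mu\in\Lambda$;
\item[(e)] $(\bA^i+\lambda+\mu,\ \bA+\mu)$ with $\lambda\in\Lambda_i$ and $\mu\notin\Lambda_i$.
\end{itemize}
\end{proposition}

\begin{proof}
Put $S_0=S\cap S'$.
The sets $S$, $S'$ and $S_0$ are standard.
Fix a value $t$ of $S$, and let $t'$ run over the values of $S$ agreeing with $t$ on $S_0$.
Call $t'$ \emph{general} if
\begin{itemize}
\item no curve of $t'$ outside $S_0$ is a curve of $t$ or contains a point of $t$ outside $S_0$, and
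\item no point of $t'$ outside $S_0$ is a point of $t$ or lies on a curve of $t$ outside $S_0$.
\end{itemize}
One enumerates the $t'$ by choosing curves as in Lemma \ref{lem: count}, or points on a curve or on $U$.
Generality only enlarges $\Pi'$ or removes a proper closed subset of bounded degree at each step.
So all but a proportion $O(q^{-1/2})$ of the $t'$ are general.

Let $Z(t,t')$ be the number of pairs of configurations which extend $t$ and $t'$ respectively and agree on $S'$.
We claim that, for general $t'$,
\begin{equation}\label{eq: Z}
Z(t,t')\geq(1-O(q^{-1/2}))\,q^e,\qquad e=2d(S)+d(S')-d(S_0).
\end{equation}

In (a) and (b), choose $P_\mu$ in $\approx q$ ways, and extend the two resulting values of $S\cup S'$ independently by Lemma \ref{lem: extension}.
This gives $\approx q^{1+2(d(S)-1)}$ pairs, and $e=2d(S)-1$.

In (c), choose the curves and points of the $i$-th block as in the proof of Lemma \ref{lem: extension}, avoiding the points of both $t$ and $t'$ that belong to other blocks.
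This gives $\approx q^{d(S)}$ pairs, and $e=d(S)$ because $d(S_0)=d(S)+d(S')$.

In (d), let $\Pi$ be the set of points of $t$ and $t'$, so that $|\Pi|\leq3$ and $e=\dim\cB-|\Pi|$.
Apply Lemma \ref{lem: count} to $\cB$ and to the distinct curves occurring in $t$ or $t'$, taking for $\Pi'$ the points of $U\setminus\Pi$ on two of these curves.
Each object counted gives a different pair.

In (e), put $\delta=\sum_{\alpha\in I_i}\dim\cS_\alpha$.
Choose the curves of the $i$-th block so that the curve belonging to $\lambda$ contains the two points assigned to $P_\lambda$ by $t$ and $t'$.
There are $\approx q^{\delta-2}$ choices which give values of $S\cup S'$ together with both $t$ and $t'$.
Extend these two values independently.
The total exponent is $\delta-2+2d(S\cup S')=e$.
This proves \eqref{eq: Z}.

Now regard $K=\E_S\E_{S'}\E_S$ as a matrix indexed by $W$.
By Lemma \ref{lem: extension}, its entry at two configurations extending $t$ and $t'$ is $\approx Z(t,t')q^{-2d(S)-d(S')}$.
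For general $t'$ this is at least $(1-O(q^{-1/2}))q^{-d(S_0)}$, while the corresponding entry of $\E_{S_0}$ is $\approx q^{-d(S_0)}$.
The rows of both matrices are probability vectors.
Hence every row of the symmetric matrix $K-\E_{S_0}$ has $\ell^1$-norm $O(q^{-1/2})$, and $\|K-\E_{S_0}\|=O(q^{-1/2})$.
Finally, $T=\E_S\E_{S'}-\E_{S_0}$ satisfies $TT^*=K-\E_{S_0}$.
\end{proof}

\section{Rigidity of additive relations}\label{sec: rigidity}

We now pass from these estimates to an exact statement.
Fix nonzero real numbers $w_\alpha$ such that
\begin{equation}\label{eq: balance}
\sum_{\alpha\in I_i}w_\alpha n_\alpha=0\qquad(0\leq i\leq m),
\end{equation}
and put $w_\lambda=w_\alpha$ for $\lambda=(\alpha,\nu)$.
The set of values of $\bA+(\alpha,\nu)$ does not depend on $\nu$, and we write a function on it as $a_\alpha(\bA,P)$.
The set of values of $N^i+\lambda$ does not depend on $\lambda\in\Lambda_i$, and we write a function on it as $b_i(N^i,P)$.

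\begin{theorem}\label{thm: rigidity}
Let $q$ be sufficiently large in terms of the families and the $w_\alpha$.
Let $v$, $a_\alpha$, $b_i$ be real functions such that
\begin{equation}\label{eq: relation}
v(\bA)+\sum_{\alpha,\nu}w_\alpha\,a_\alpha(\bA,P_{(\alpha,\nu)})=\sum_{i=0}^m\sum_{\lambda\in\Lambda_i}w_\lambda\,b_i(N^i,P_\lambda)
\end{equation}
for every configuration.
Then there are functions $\bar a_\alpha$ and $h_i$ with
\begin{equation}\label{eq: split}
a_\alpha(\bA,P)=\bar a_\alpha(\bA)+h_i(\bA^i,P)\qquad(\alpha\in I_i).
\end{equation}
For every such decomposition, $v=-\sum_\alpha w_\alpha n_\alpha\bar a_\alpha$.
\end{theorem}

\begin{proof}
The following operations preserve \eqref{eq: relation}, the first because of \eqref{eq: balance}.
\begin{enumerate}
\item Subtract from $b_j$ a function of $N^j$.
\item Subtract one function $h(\bA^j,P)$ from $b_j$ and from all $a_\alpha$ with $\alpha\in I_j$.
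\item For $i<j$ and a function $g(N^{ij},P,P')$, subtract $\sum_{\lambda\in\Lambda_i}w_\lambda g(N^{ij},P_\lambda,P')$ from $b_j(N^j,P')$, and add $\sum_{\mu\in\Lambda_j}w_\mu g(N^{ij},P,P_\mu)$ to $b_i(N^i,P)$.
\item Subtract a function $c(\bA)$ from $a_\alpha$, and add $w_\alpha n_\alpha c$ to $v$.
\end{enumerate}
Give the domain of each function its uniform probability measure.
For $j=m,m-1,\dots,0$ in turn, make $b_j$ orthogonal to all functions which can be subtracted from it in (1)--(3).
Then use (4) to make each $a_\alpha$ orthogonal to the functions of $\bA$.
We will show that, after this normalization, $v=0$ and all $a_\alpha=0$.

Let $a_\lambda\in H_{\bA+\lambda}$ and $b_\lambda\in H_{N^i+\lambda}$ be the functions on $W$ obtained by substituting $P=P_\lambda$, where $\lambda=(\alpha,\nu)\in\Lambda_i$.
By Lemma \ref{lem: extension} we have $\|a_\lambda\|\approx\|a_\alpha\|$ and $\|b_\lambda\|\approx\|b_i\|$.
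The same lemma and the normalization give
\begin{equation}\label{eq: small}
\|\E_\bA a_\lambda\|=O(\varepsilon)\|a_\alpha\|,\qquad
\|\E_{N^i}b_\lambda\|+\|\E_{\bA^i+\lambda}b_\lambda\|=O(\varepsilon)\|b_i\|.
\end{equation}
Call $f$ and $f'$ \emph{almost orthogonal} if $\langle f,f'\rangle=O(\varepsilon)\|f\|\|f'\|$.
Put $y_i=\sum_{\lambda\in\Lambda_i}w_\lambda b_\lambda$.
We claim that $v$, the $a_\lambda$ and the $y_i$ are pairwise almost orthogonal.
The letters (a)--(e) below refer to Proposition \ref{prop: mixing}.

For $v$ and the $a_\lambda$, this follows from (a) and \eqref{eq: small}.
By (b) and \eqref{eq: small}, the $b_\lambda$ with $\lambda\in\Lambda_i$ are pairwise almost orthogonal.
So $\|y_i\|$ is bounded above and below by positive constant multiples of $\|b_i\|$.

Next let $f\in H_{\bA+\mu}$ and $\lambda\in\Lambda_i$.
By (d),
\[\langle f,b_\lambda\rangle=\langle f,\E_{S_0}b_\lambda\rangle+O(\varepsilon)\|f\|\|b_i\|,\qquad S_0=(\bA+\lambda+\mu)\cap(N^i+\lambda).\]
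If $\mu\in\Lambda_i$, then $S_0=\bA^i+\lambda$ and \eqref{eq: small} applies.
Otherwise $S_0=\bA^i+\lambda+\mu$, and (e) allows us to replace $\E_{S_0}b_\lambda$ by $\E_{\bA^i+\mu}b_\lambda$ with an error of the same size.
Since $\bA^i+\mu\subset N^i$, \eqref{eq: small} applies again.
Thus $y_i$ is almost orthogonal to $v$ and to every $a_\mu$.

Finally let $i<j$ and $\mu\in\Lambda_j$.
Define $g(N^{ij},P,P')$ to be the mean of $b_i(N^i,P)$ over the elements of its domain with the given $N^{ij}$ and $P$, and with $P_\mu=P'$.
For every $\lambda\in\Lambda_i$, Lemma \ref{lem: extension} gives
\[\|\E_{N^{ij}+\lambda+\mu}b_\lambda-g(N^{ij},P_\lambda,P_\mu)\|=O(\varepsilon)\|b_i\|.\]
Hence (c) yields
\[\langle y_i,b_\mu\rangle=\Bigl\langle\sum_{\lambda\in\Lambda_i}w_\lambda g(N^{ij},P_\lambda,P_\mu),\,b_\mu\Bigr\rangle+O(\varepsilon)\|b_i\|\|b_j\|.\]
The sum has norm $O(\|b_i\|)$ and is one of the functions in (3), to which $b_j$ is orthogonal on its own domain.
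By Lemma \ref{lem: extension}, the right-hand side is $O(\varepsilon)\|b_i\|\|b_j\|$.
This proves the claim.

Equation \eqref{eq: relation} now says that a bounded number of pairwise almost orthogonal vectors have sum zero.
For large $q$ they all vanish, so $v=0$ and $a_\alpha=0$.
Undoing the operations gives a decomposition \eqref{eq: split} with $v=-\sum w_\alpha n_\alpha\bar a_\alpha$.

It remains to compare two decompositions.
Suppose that $\bar a_\alpha(\bA)+h_i(\bA^i,P)=0$ for all $\alpha\in I_i$, and fix a value of $\bA^i$.
By Lemma \ref{lem: extension}, any two points of $U(\F_q)$ off these curves occur as $P_{(\alpha,1)}$ and $P_{(\alpha,2)}$ in a configuration extending this value.
So $h_i(\bA^i,P)$ is independent of $P$, and $\bar a_\alpha$ is independent of $\alpha\in I_i$.
By \eqref{eq: balance}, $\sum_{\alpha\in I_i}w_\alpha n_\alpha\bar a_\alpha=0$.
\end{proof}

\part{Symbols: the Poincar\'e lemma and the motivic Lie coalgebra}\label{part: symbols}

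We show that a linear form on the cokernel of $\kappa_m$ produces relations of the form \eqref{eq: relation}, and deduce that it vanishes.
We then draw the homological consequences.
Let $F=k(Y)$ and $V=F^\times\otimes\Q$.
Since $k^\times$ is torsion, we may identify $V$ with the space of $\Q$-linear combinations of principal divisors on $Y$, and we write it additively.

\section{Residues of symbols}\label{sec: residues}

This section describes $\Kb_2$ in terms of local intersection numbers.

A \emph{branch} on $Y$ is a curve $C$ together with a closed point of its normalization.
The image of this point in $Y$ is the \emph{centre} of the branch.
If $C$ is smooth at $P$, we write $(C,P)$ for the branch with centre $P$.
Let $\mathfrak B(Y)$ be the $\Q$-vector space with the branches as basis.
The tame symbol of $\{f,u\}$ along $C$ is the restriction of $\pm u^{v_C(f)}/f^{v_C(u)}$ to $C$.
Taking its divisor on the normalization of each $C$ defines
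\[\partial\colon K_2(F)\otimes\Q\to\mathfrak B(Y).\]
In an element of the image, the coefficients of the branches of a given curve have sum zero.
So do the coefficients of the branches with a given centre, because the Gersten sequence is a complex.

The kernel of $\partial$ consists of the classes whose tame symbols vanish in every $k(C)^\times\otimes\Q$.
Thus $\partial$ embeds $\Kb_2$ in $\mathfrak B(Y)$.
The kernel does not change when we blow up a point.
Indeed, on the blow-up the image of such a class involves only branches of the exceptional curve, and it vanishes by the second relation above.
Hence $\Kb_2$ depends only on $F$.

For branches $\beta,\beta'$ of distinct curves, let $(\beta\cdot\beta')$ be their local intersection number, which is zero if the centres differ.
We extend this notation linearly to divisors.
For $\Q$-divisors $G$ and $G'$ without common component, put
\begin{equation}\label{eq: bracket}
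[G,G']=\sum_\beta m_\beta\,(\beta\cdot G')\,\beta-\sum_{\beta'}m'_{\beta'}\,(G\cdot\beta')\,\beta'\in\mathfrak B(Y).
\end{equation}
Here $\beta$ runs over the branches of components of $G$, and $m_\beta$ is the multiplicity of the component in $G$. The second sum is defined in the same way for $G'$.
If $f,u\in V$ have no common component, then $\partial\{f,u\}=[f,u]$ by the definition of the tame symbol.

\section{The Poincar\'e lemma}\label{sec: poincare}

This section is devoted to the main theorem.

\begin{theorem}\label{thm: main}
The map $\kappa_m\colon\Sym^{m+1}V\otimes V\to\Sym^mV\otimes\Kb_2$ is surjective for every $m\geq0$.
\end{theorem}

\subsection{Reduction to an inductive statement}

Let $\varphi$ be a linear form on $\Sym^mV\otimes\Kb_2$ which kills the image of $\kappa_m$.
It is enough to show that $\varphi(\theta^m\otimes\{f,f'\})=0$ for given $\theta,f,f'\in V$.

After blowing up $Y$, we may assume that these three divisors are supported on a simple normal crossing divisor $D$.
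The space $\Pic(Y)\otimes\Q$ is finite-dimensional, since $\Pic^0(Y)$ is torsion over $k$.
Enlarge $D$, keeping simple normal crossings, by three disjoint sets of general very ample curves, each set spanning $\Pic(Y)\otimes\Q$.
Let $V_D\subset V$ be the subspace of divisors supported on $D$, and write $\theta=\sum_\Gamma\theta_\Gamma\Gamma$ for $\theta\in V_D$.
For distinct components $\Gamma,\Gamma'$, one of the three sets contains neither.
So the linear forms $\theta_\Gamma$ and $\theta_{\Gamma'}$ on $V_D$ are independent.
Also, every component contains a node of $D$.
We use Part \ref{part: curves} with this $D$.

Put $\omega=\partial\{f,f'\}$.
It is a combination of the branches $(\Gamma,x)$ with $x$ a node, whose coefficients have sum zero at each node and on each component.
Extend $\varphi$ to a linear form on $\Sym^mV\otimes\mathfrak B(Y)$, written $\gamma(p;z)$.

Call a curve \emph{movable} if it is a member of a pinned family and contains no node of $D$.
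A \emph{movable divisor} is a difference $A-A'\in V$ of linearly equivalent movable curves.
Theorem \ref{thm: main} follows from the case $j=m$ of the next proposition.

\begin{proposition}\label{prop: induction}
Let $0\leq j\leq m$, and let $g_{j+1},\dots,g_m$ be movable divisors formed from $2(m-j)$ distinct curves.
Then $\gamma(\theta^jg_{j+1}\cdots g_m;\omega)=0$ for all $\theta\in V_D$.
\end{proposition}

The rest of the section proves this, assuming it for all smaller values of $j$.

\subsection{Test families}

On each component $\Gamma$ choose a smooth point $Q_\Gamma$ of $D$ which lies on none of the given movable curves.
At each node $x$, order the two components as $\Gamma,\Gamma'$, and let $y,z$ be their respective local equations.
Choose a set $\Sigma$ of $j+1$ positive integers such that, for every node $x$ and every $s\in\Sigma$, no form $\theta_{\Gamma''}$ vanishes identically on the hyperplane
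\[V_{x,s}=\{\theta\in V_D\mid s\theta_\Gamma+\theta_{\Gamma'}=0\}.\]
This excludes only finitely many integers $s$.

Let $Z_{x,s}$ be the Cartier divisor on $D$ supported at $x$ with equation $y-z^s$.
It has degree $s$ on $\Gamma$ and degree $1$ on $\Gamma'$.
A line bundle on $D$ of degree zero on every component is torsion, being a $k$-point of an algebraic group over a finite field.
Choose $M\geq1$ such that all the divisors $M(Z_{x,s}-sQ_\Gamma-Q_{\Gamma'})$ are principal on $D$, and fix $\tau>M\max\Sigma$.

Let $L$ be a sufficiently large and divisible power of an ample line bundle, and put $\ell_\Gamma=L\cdot\Gamma$.
Then $\ell_\Gamma>\tau$ and $L|_D\cong\mathcal O_D(Z_0)$, where $Z_0=\sum_\Gamma\ell_\Gamma Q_\Gamma$.
There are sections $\sigma_0$ and $\sigma_{x,s}$ of $L$ such that
\begin{itemize}
\item $\sigma_0|_D$ has divisor $Z_0$;
\item $\sigma_{x,s}|_D$ has divisor $Z_0+M(Z_{x,s}-sQ_\Gamma-Q_{\Gamma'})$, and $\sigma_{x,s}$ is congruent modulo $\mathfrak m_x^\tau$ to $(y-z^s)^M$ times a local generator of $L$.
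\end{itemize}
Indeed, a section on $D$ with the second divisor is, near $x$, the product of $(y-z^s)^M$ and a generator.
Lifting the generator extends it to the subscheme with ideal $\mathcal I_D\cap\mathfrak m_x^\tau$, and Serre vanishing extends it to $Y$.
The section $\sigma_0$ is obtained from Serre vanishing directly.
Adding $H^0(Y,L(-\tau D))$ to these sections gives pinned families $\cB_0$ and $\cB_{x,s}$, which we call the \emph{test families}.

Let $\beta'$ be a branch at $x$ of a member of $\cB_{x,s}$, and let $a,b\geq1$ be the orders of $y,z$ along it.
If $a\neq sb$, the order of $(y-z^s)^M$ along $\beta'$ is $M\min(a,sb)<\tau\min(a,b)$.
This contradicts the congruence above.
Hence
\begin{equation}\label{eq: slope}
(\Gamma\cdot\beta')=s\,(\Gamma'\cdot\beta').
\end{equation}

\subsection{Auxiliary families}

Fix $\tau'>\max_\Gamma\ell_\Gamma$ and a sufficiently ample line bundle $L'$.
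For each $\Gamma$, choose a section of $L'$ which is congruent modulo $\mathfrak m_{Q_\Gamma}^{\tau'}$ to a local equation of $\Gamma$ times a generator, and which vanishes at no node and at no other $Q_{\Gamma''}$.
Choose also a section which vanishes at no node and at no $Q_\Gamma$.
Adding $H^0(Y,L'(-\tau'D))$ gives pinned families $\cS_\Gamma$ and $\cS'$, whose members are movable.

Let $\beta'$ be a branch at $Q_\Gamma$ of the divisor of a section in a test family.
Then $(\Gamma\cdot\beta')\leq\ell_\Gamma<\tau'$, so
\begin{equation}\label{eq: shadow}
(\dv\sigma\cdot\beta')=(\Gamma\cdot\beta')\qquad(\sigma\in\cS_\Gamma).
\end{equation}
It follows that every test family is compatible with every $\cS_\Gamma$.
The families $\cS'$ and those of the given movable curves do not meet a test family on $D$, so they too are compatible with it.

We now form $m+1$ blocks as in \S\ref{sec: configurations}, with weights depending on $\theta\in V_D$.
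\begin{itemize}
\item For $0\leq i\leq j$, the $i$-th block has, for each $\Gamma$, a member $A_{i\Gamma}$ of $\cS_\Gamma$ of weight $-\theta_\Gamma$ and a member $A'_{i\Gamma}$ of $\cS'$ of weight $\theta_\Gamma$.
We put
\[G_i=\theta+\sum_\Gamma\theta_\Gamma(A'_{i\Gamma}-A_{i\Gamma})\in V.\]
\item For $j<i\leq m$, the $i$-th block has two curves $A_i$ and $A_i'$, of weights $1$ and $-1$, varying in the pinned families of the two curves of $g_i$.
We put $G_i=A_i-A_i'\in V$.
\end{itemize}
Write $\gamma_i(z)=\gamma(G_0\cdots\widehat{G_i}\cdots G_m;z)$.
This depends only on $z$, $\bA^i$ and $\theta$.
As a function of $\theta$, it is a form of degree $j$ if $i\leq j$, and of degree $j+1$ if $i>j$.

\subsection{The additive relation}

Let $B$ and $B'$ be members of test families, possibly of different ones.
They lie in $|L|$, so $B-B'\in V$, and they share no component with any $G_i$.
Since $\varphi$ kills $\kappa_m(G_0\cdots G_m\otimes(B-B'))$, the number
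\[\Phi(\bA)=\sum_{i=0}^m\gamma_i([G_i,B])\]
depends neither on $B$ nor on the test family.

Call $\theta$ \emph{adapted} to $\cB_0$ if all $\theta_\Gamma$ are nonzero, and adapted to $\cB_{x,s}$ if in addition $\theta\in V_{x,s}$.
Let $\theta$ be adapted to a test family $\cB$, and let $B$ be a member of $\cB$.
By \eqref{eq: slope} and \eqref{eq: shadow}, we have $(G_i\cdot\beta')=0$ for all $i$ and all branches $\beta'$ of $B$ with centre on $D$.
This has two consequences.
First, the weights satisfy \eqref{eq: balance}, because the total intersection number $G_i\cdot B$ is zero.
Second, these branches $\beta'$ do not occur in $[G_i,B]$.
So \eqref{eq: bracket} gives, for every configuration,
\begin{equation}\label{eq: Phi}
\Phi=R_\cB+\sum_{i=0}^m\ \sum_{\lambda=(\alpha,\nu)\in\Lambda_i}w_\alpha\bigl(\gamma_i(A_\alpha,P_\lambda)-\gamma_i(B,P_\lambda)\bigr),
\end{equation}
where the contribution $R_\cB$ of the points of $D$ depends only on $\bA$ and $\theta$.
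To write it out, put
\[r_\Gamma=\sum_{i\leq j}\bigl(\gamma_i(\Gamma,Q_\Gamma)-\gamma_i(A_{i\Gamma},Q_\Gamma)\bigr),\qquad c_{\Gamma,x}=\sum_{i\leq j}\gamma_i(\Gamma,x).\]
Then $R_{\cB_0}=\sum_\Gamma\ell_\Gamma\theta_\Gamma r_\Gamma$, and
\begin{equation}\label{eq: R}
R_{\cB_{x,s}}-R_{\cB_0}=Ms\,\theta_\Gamma(c_{\Gamma,x}-r_\Gamma)+M\theta_{\Gamma'}(c_{\Gamma',x}-r_{\Gamma'}).
\end{equation}

Choose a finite set $\Theta\subset V_D$ of vectors with all $\theta_\Gamma\neq0$, so large that a form of degree at most $j+1$ which vanishes on $\Theta$ (resp.\ on $\Theta\cap V_{x,s}$) vanishes on $V_D$ (resp.\ on $V_{x,s}$).
Choose $q$ so that the given movable curves are defined over $\F_q$, and so that Theorem \ref{thm: rigidity} applies to each test family with each $\theta\in\Theta$ adapted to it.

Equation \eqref{eq: Phi} has the form \eqref{eq: relation}, with
\[v=R_\cB-\Phi,\qquad a_\alpha(\bA,P)=\gamma_i(A_\alpha,P),\qquad b_i(N^i,P)=\gamma_i(B,P).\]
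The functions $a_\alpha$ and their domains do not depend on $\cB$.
For each $i$, the tuples $(a_\alpha)_{\alpha\in I_i}$ admitting a decomposition \eqref{eq: split} form a linear space, on which we fix a linear choice of decomposition.
By Theorem \ref{thm: rigidity} for $\cB_0$, our tuple lies in this space for $\theta\in\Theta$, and hence for all $\theta\in V_D$.
We obtain functions $\bar a_\alpha$ which are independent of $\cB$.
Those attached to the curves $A_{i\Gamma}$ are forms of degree $j$ in $\theta$, and we denote them by $\bar a_{i\Gamma}$.
The last assertion of Theorem \ref{thm: rigidity} gives
\begin{equation}\label{eq: Phi2}
\Phi=R_\cB+\sum_\alpha w_\alpha\,n(\cS_\alpha,\cB)\,\bar a_\alpha
\end{equation}
for every test family $\cB$ and every $\theta\in\Theta$ adapted to it.

\subsection{Variation of the slope}

Fix a value of $\bA$ with $G_i=g_i$ for $i>j$.
It exists by Lemma \ref{lem: extension}.
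Put $e_\Gamma=r_\Gamma+\sum_{i\leq j}\bar a_{i\Gamma}$.

When $\cB_0$ is replaced by $\cB_{x,s}$, the numbers $n(\cS_\Gamma,\cB)$ and $n(\cS_{\Gamma'},\cB)$ increase by $Ms$ and $M$ respectively, by \eqref{eq: shadow}.
The other numbers $n(\cS_\alpha,\cB)$ do not change.
Subtracting the two instances of \eqref{eq: Phi2} and using \eqref{eq: R}, we get
\[s\theta_\Gamma(c_{\Gamma,x}-e_\Gamma)+\theta_{\Gamma'}(c_{\Gamma',x}-e_{\Gamma'})=0\qquad(\theta\in\Theta\cap V_{x,s}).\]
For these $\theta$ we have $\theta_{\Gamma'}=-s\theta_\Gamma\neq0$, so
\begin{equation}\label{eq: coboundary}
c_{\Gamma,x}-c_{\Gamma',x}=e_\Gamma-e_{\Gamma'}.
\end{equation}
Both sides are forms of degree $j$ in $\theta$.
They agree on the $j+1$ distinct hyperplanes $V_{x,s}$, $s\in\Sigma$, and therefore on all of $V_D$.

Write $\omega=\sum_x\rho_x\bigl((\Gamma,x)-(\Gamma',x)\bigr)$.
Its coefficients have sum zero on each component, so \eqref{eq: coboundary} gives
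\[\sum_{i\leq j}\gamma_i(\omega)=\sum_x\rho_x(e_\Gamma-e_{\Gamma'})=0.\]
Expand the left-hand side using the definition of $G_0,\dots,G_j$.
We find $(j+1)\gamma(\theta^jg_{j+1}\cdots g_m;\omega)$, together with terms in which some factors $\theta$ are replaced by multiples of movable divisors $A'_{l\Gamma}-A_{l\Gamma}$ from different blocks.
All the movable curves in such a term are distinct, so it vanishes by the induction hypothesis.
For $j=0$ there are no such terms.
This proves Proposition \ref{prop: induction} and Theorem \ref{thm: main}.
\qed

\section{Koszulity and freeness}\label{sec: freeness}

It remains to deduce Theorem \ref{thm: B}.

By a \emph{weighted algebra} we mean a commutative differential graded $\Q$-algebra $\cN=\bigoplus_{n\geq0}\cN(n)$ with an additional weight grading, preserved by the differential, such that $\cN(0)=\Q$.
It is \emph{minimal} if it is free as a graded commutative algebra and its differential is decomposable.
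By induction on the weight, every weighted algebra has a minimal model, and a quasi-isomorphism of minimal algebras is an isomorphism.
A minimal algebra generated in degree one is the standard complex $\bigwedge^*\cL$ of a positively graded Lie coalgebra $\cL$.
Cofreeness is meant in the category of such Lie coalgebras.

The next proof adjoins a primitive to each logarithmic class.
For a single class, this is the construction used by Kim and Hain \cite{KH}, and with coefficients by Yamada \cite[\S4]{Ya}, to describe Hyodo--Kato cohomology.

\begin{proposition}\label{prop: minimal}
Let $\cN$ be a weighted algebra whose cohomology algebra is $\Kb$, with $\Kb_n$ in degree $n$ and weight $n$.
Then its minimal model is $\bigwedge^*\cL$ for a Lie coalgebra $\cL$ with $\cL_1=V$, and $\cL/\cL_1$ is cofree.
\end{proposition}

\begin{proof}
Let $\cM$ be the minimal model.
Then $\cM(1)=V$ in degree one, and $\overline\cM=\cM/(V)$ is minimal.
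Form
\[\cM[\log]=\Sym V\otimes\cM,\]
where the copy $\log f$ of $f\in V$ in the first factor has degree zero and weight one, and $d\log f=f\in\cM(1)$.
We use two filtrations, both finite in each weight.

First filter by the total weight contributed by the generators of $\cM$ of weight at least two.
The associated graded complex is $(\Sym V\otimes\bigwedge^*V)\otimes\overline\cM$, and its first factor has cohomology $\Q$.
So the projection $\cM[\log]\to\overline\cM$ is a quasi-isomorphism.

Next filter by the degree in $\Sym V$.
The first page of the spectral sequence is the complex
\begin{equation}\label{eq: koszul}
\Sym V\longrightarrow\Sym V\otimes V\xrightarrow{\ \kappa\ }\Sym V\otimes\Kb_2
\end{equation}
in degrees $0,1,2$.
The first map has kernel $\Q$, and the second is surjective by Theorem \ref{thm: main}.
Hence $H^*(\overline\cM)=\Q\oplus H^1(\overline\cM)$.

Let $\mathcal C$ be the cofree Lie coalgebra on $H^1(\overline\cM)$.
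The cohomology of $\bigwedge^*\mathcal C$ is also $\Q\oplus H^1(\overline\cM)$.
Send the cogenerators to cocycles representing them.
This extends to a morphism $\bigwedge^*\mathcal C\to\overline\cM$ by induction on the length of brackets, since the obstructions lie in $H^2(\overline\cM)=0$.
It is a quasi-isomorphism of minimal algebras, hence an isomorphism.
So $\cM$ is generated in degree one, and $\cL/\cL_1\cong\mathcal C$.
\end{proof}

\begin{corollary}
For every $Y$, the algebra $\Kb$ is Koszul.
If $J$ is the kernel of $\bigwedge^*V\to\Kb$, then $\Tor_i^{\bigwedge^*V}(J,\Q)$ is concentrated in weight $i+2$ for all $i\geq0$.
\end{corollary}

\begin{proof}
Apply Proposition \ref{prop: minimal} to $\Kb$ with zero differential.
The bar construction of a minimal algebra generated in degree one has cohomology only in degree zero.
So the same holds for $\Kb$, which means that $\Tor_i^{\Kb}(\Q,\Q)$ is concentrated in weight $i$.

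By the Koszul resolution of $\Q$ over $\bigwedge^*V$, the weight $n$ part of $\Tor_i^{\bigwedge^*V}(\Kb,\Q)$ is the cohomology of \eqref{eq: koszul} at $\Sym^iV\otimes\Kb_{n-i}$.
For $i>0$ it vanishes unless $n=i+1$.
Now use $\Tor_i(J,\Q)=\Tor_{i+1}(\Kb,\Q)$.
\end{proof}

The following lemma is standard.
We include its proof to make the role of Parshin's conjecture explicit.

\begin{lemma}\label{lem: parshin}
Suppose that $K_i(Y)\otimes\Q=0$ for $i>0$.
Then the motivic cohomology $H^b(F,\Q(n))$ vanishes for $b\neq n$, and $K^M_*(F)\otimes\Q=\Kb$.
\end{lemma}

\begin{proof}
The assertions in weights $n\leq1$, the vanishing for $b>n$, and the equality $H^n(F,\Q(n))=K_n^M(F)\otimes\Q$ hold for every field.
For $n\geq2$ consider the coniveau spectral sequence
\[E_1^{a,b}=\bigoplus_{x\in Y^{(a)}}H^{b-a}(k(x),\Q(n-a))\Longrightarrow H^{a+b}(Y,\Q(n)).\]
The rational $K$-groups of $k$ vanish in positive degrees \cite{Qu}, and those of the function field of a curve over $k$ vanish in degrees at least two \cite{Hd}.
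So for $a\geq1$ we have $E_1^{a,b}=0$ unless $b=n=2$.
By hypothesis $H^b(Y,\Q(n))=0$ for $b\leq n$.
It follows that $E_1^{0,b}=0$ unless $b=n=2$.
In that case the differential $d_1$, which is the tame symbol, is injective.
\end{proof}

Bloch and K\v r\'\i\v z \cite{BK} attach to $F$ a weighted algebra $\cN(F)$ of algebraic cycles, whose cohomology algebra is $\bigoplus_{b,n}H^b(F,\Q(n))$.
They define $\cL(F)$ as the indecomposables of $H^0$ of its bar construction.
Their $K(\pi,1)$-conjecture says that the minimal model of $\cN(F)$ is generated in degree one, in which case it is $\bigwedge^*\cL(F)$.

\begin{theorem}\label{thm: motivic}
Suppose that $K_i(Y)\otimes\Q=0$ for $i>0$.
Then the $K(\pi,1)$-conjecture holds for $F=k(Y)$, and $\cL(F)/\cL_1(F)$ is cofree.
\end{theorem}

\begin{proof}
By Lemma \ref{lem: parshin}, Proposition \ref{prop: minimal} applies to $\cN(F)$.
\end{proof}

\begin{corollary}
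If there is a dominant rational map from a product of two curves to $Y$, then $K^M_*(F)\otimes\Q=\Kb$ and the conclusions of Theorem \ref{thm: motivic} hold.
In particular, \eqref{eq: freeness} holds for $\Fpbar(x,y)$ and for the function fields of abelian and Kummer surfaces over $\Fpbar$.
\end{corollary}

\begin{proof}
Over any sufficiently large finite field of definition, the rational Chow motive of $Y$ is a summand of the motive of a blow-up of a product of smooth projective curves.
So it is of abelian type, and $Y$ satisfies the Tate conjecture by \cite{Ta}.
Kahn \cite[Corollaire 2.2]{Ka}, extending work of Soul\'e and Geisser, proved that the groups $K_i$ with $i>0$ of a smooth projective variety over a finite field with these two properties are torsion.
Passing to the limit over finite fields gives the hypothesis of Lemma \ref{lem: parshin} and Theorem \ref{thm: motivic}.
\end{proof}

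\begin{thebibliography}{CGRR}

\bibitem[Ar]{Ar} M. Artin, \emph{Some numerical criteria for contractability of curves on algebraic surfaces}, Amer. J. Math. \textbf{84} (1962), 485--496.

\bibitem[BGS]{BGS} A. Beilinson, V. Ginzburg and V. Schechtman, \emph{Koszul duality}, J. Geom. Phys. \textbf{5} (1988), 317--350.

\bibitem[BK]{BK} S. Bloch and I. K\v r\'\i\v z, \emph{Mixed Tate motives}, Ann. of Math. (2) \textbf{140} (1994), 557--605.

\bibitem[CGRR]{CGRR} S. Charlton, H. Gangl, D. Radchenko and D. Rudenko, \emph{On the Goncharov depth conjecture and polylogarithms of depth two}, arXiv:2210.11938.

\bibitem[Du]{Du} C. Dupont, \emph{Progr\`es r\'ecents sur la conjecture de Zagier et le programme de Goncharov}, S\'eminaire Bourbaki, arXiv:2109.01702.

\bibitem[Ga]{Ga} H. Garland, \emph{$p$-adic curvature and the cohomology of discrete subgroups of $p$-adic groups}, Ann. of Math. (2) \textbf{97} (1973), 375--423.

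\bibitem[Go1]{Go1} A. B. Goncharov, \emph{Polylogarithms and motivic Galois groups}, Motives (Seattle, WA, 1991), Proc. Sympos. Pure Math. \textbf{55}, Part 2, Amer. Math. Soc., 1994, 43--96.

\bibitem[Go2]{Go2} A. B. Goncharov, \emph{Geometry of configurations, polylogarithms, and motivic cohomology}, Adv. Math. \textbf{114} (1995), 197--318.

\bibitem[Hd]{Hd} G. Harder, \emph{Die Kohomologie $S$-arithmetischer Gruppen \"uber Funktionenk\"orpern}, Invent. Math. \textbf{42} (1977), 135--175.

\bibitem[Hr]{Hr} J. Harris, \emph{Galois groups of enumerative problems}, Duke Math. J. \textbf{46} (1979), 685--724.

\bibitem[Ho]{Ho} W. Hoeffding, \emph{A class of statistics with asymptotically normal distribution}, Ann. Math. Statistics \textbf{19} (1948), 293--325.

\bibitem[Jo]{Jo} J.-P. Jouanolou, \emph{Th\'eor\`emes de Bertini et applications}, Progr. Math. \textbf{42}, Birkh\"auser, 1983.

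\bibitem[Ka]{Ka} B. Kahn, \emph{\'Equivalences rationnelle et num\'erique sur certaines vari\'et\'es de type ab\'elien sur un corps fini}, Ann. Sci. \'Ecole Norm. Sup. (4) \textbf{36} (2003), 977--1002.

\bibitem[KH]{KH} M. Kim and R. M. Hain, \emph{A de Rham--Witt approach to crystalline rational homotopy theory}, Compos. Math. \textbf{140} (2004), 1245--1276.

\bibitem[KRS]{KRS} A. Kupers, D. Rudenko and I. Sierra, \emph{The Goncharov Lie coalgebra of a field}, arXiv:2606.23863.

\bibitem[LW]{LW} S. Lang and A. Weil, \emph{Number of points of varieties in finite fields}, Amer. J. Math. \textbf{76} (1954), 819--827.

\bibitem[Po1]{Po1} L. Positselski, \emph{Koszul property and Bogomolov's conjecture}, Int. Math. Res. Not. (2005), no. 31, 1901--1936.

\bibitem[Po2]{Po2} L. Positselski, \emph{Mixed Artin--Tate motives with finite coefficients}, Mosc. Math. J. \textbf{11} (2011), 317--402.

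\bibitem[Qu]{Qu} D. Quillen, \emph{On the cohomology and $K$-theory of the general linear groups over a finite field}, Ann. of Math. (2) \textbf{96} (1972), 552--586.

\bibitem[Tao]{Tao} T. Tao, \emph{Expanding polynomials over finite fields of large characteristic, and a regularity lemma for definable sets}, Contrib. Discrete Math. \textbf{10} (2015), 22--98.

\bibitem[Ta]{Ta} J. Tate, \emph{Endomorphisms of abelian varieties over finite fields}, Invent. Math. \textbf{2} (1966), 134--144.

\bibitem[Ya]{Ya} K. Yamada, \emph{Hyodo--Kato theory with syntomic coefficients}, arXiv preprint, 2020.

\end{thebibliography}

\end{document}
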